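# Poisson structures on Grassmannians and the classical Yang–Baxter equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gekhtman, Shapiro, Stolin and Vainshtein described, in terms of r-matrices, the Poisson structures on the Grassmannian $\mathrm{Gr}(k,n)$ that are compatible with its cluster structure. We remove the compatibility hypothesis. For $3\le k\le n-3$, the holomorphic Poisson structures on $\mathrm{Gr}(k,n)$ are in bijection with the normalized solutions of the classical Yang–Baxter equation with spectral parameter for $\mathfrak{sl}_n$. Each is therefore elliptic, trigonometric or rational. The range of $k$ is sharp, and the theorem extends to Lagrangian Grassmannians, spinor varieties and the two exceptional Hermitian symmetric spaces. For $2\le k\le n-2$ we also show that every torus-invariant Poisson structure is cluster compatible after a permutation of the columns, and that the compatible structures sweep out an irreducible component of the space of all Poisson structures.

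## 1. Introduction

We work over $\mathbb C$. For a smooth projective variety $X$ put $\mathfrak X^p=H^0(X,\wedge^pT_X)$. Let $\operatorname{Pois}(X)\subset\mathfrak X^2$ be the scheme defined by $[\pi,\pi]=0$. An action of a group $G$ on $X$ gives a map $\rho:\wedge^p\mathfrak g\to\mathfrak X^p$, whose sign we choose so that it preserves wedge products and Schouten brackets.

### 1.1. Known results

Let $T\subset SL_n$ be the diagonal torus and $\pi_{\rm st}$ the standard Poisson structure on $\mathrm{Gr}(k,n)$. The main theorem of [GSSV] identifies the cluster compatible brackets, up to scalars, with the Poisson homogeneous structures for the R-matrices with trivial Belavin–Drinfeld triple. These are the bivectors $\pi_{\rm st}+\rho(s)$ with $s\in\wedge^2\mathfrak t$. They span the space
$$\mathcal L=\mathbb C\pi_{\rm st}+\rho(\wedge^2\mathfrak t),$$
all of whose elements are compatible.

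Later classification results in this direction also impose hypotheses on the bracket. Eisner and Stella [ES] classify the brackets compatible with certain exotic cluster structures on groups. Lu and Matviichuk [LM] and Liu and Voloshyn [LV] treat torus-invariant deformations of log-canonical brackets on affine space. Further examples of Poisson structures come from constant r-matrices (see [DS]) and from bundles on curves of genus one [Po, HP].

Without such hypotheses, Poisson structures are classified on Fano threefolds of Picard rank one [LPT]. Belmans and Smirnov [BS, Introduction] record that among generalized Grassmannians the classification is known only for $\mathbb P^3$ and the quadric $Q^3$, and that it is "wide open" in higher dimension. I know of no later solution in dimension greater than three.

### 1.2. New results

Let $\mathfrak g$ be simple. Let $\Omega=\sum b_i\otimes b_i$, where $(b_i)$ is an orthonormal basis for the Killing form, and let $\mu:\mathfrak g\otimes\mathfrak g\to\mathfrak g$ be the Lie bracket.

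By an *r-matrix* we mean a meromorphic germ with values in $\mathfrak g\otimes\mathfrak g$,
$$r(z)=\frac{\Omega}{z}+r_0+r_1z+\cdots,\qquad r^{21}(-z)=-r(z),$$
that satisfies the classical Yang–Baxter equation
$$\operatorname{CYB}(r):=[r^{12},r^{13}]+[r^{12},r^{23}]+[r^{13},r^{23}]=0,\qquad r^{ij}=r^{ij}(x_i-x_j).$$
Note that $r_0\in\wedge^2\mathfrak g$. We call $r$ *normalized* if $\mu(r_0)=0$. Every r-matrix can be normalized by a gauge transformation (Lemma 5).

Belavin and Drinfeld [BD1] proved that an r-matrix extends meromorphically to $\mathbb C$ and that its poles form a discrete subgroup. According as this group has rank 2, 1 or 0, the r-matrix is, up to gauge equivalence, *elliptic*, *trigonometric* or *rational*. They listed the first two classes explicitly. Elliptic solutions exist exactly when $\mathfrak g=\mathfrak{sl}_n$. For the structure theory of rational solutions see [St].

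A flag variety $G/P$ is *cominuscule* if the nilradical $\mathfrak u$ of $\operatorname{Lie}P$ is abelian.

**Theorem A.** *Let $X=G/P$ be cominuscule, with $G$ simple of rank at least 3. For every r-matrix $r$, the bivector $\rho(r_0)$ is Poisson. The $G$-equivariant map*
$$\{\text{normalized r-matrices}\}\longrightarrow\operatorname{Pois}(X),\qquad r\longmapsto\rho(r_0),$$
*is a bijection if and only if $X$ is one of the following:*

- *$\mathrm{Gr}(k,n)$ with $3\le k\le n-3$;*
- *a Lagrangian Grassmannian $\mathrm{LG}(l,2l)$ with $l\ge3$;*
- *a spinor variety $\mathrm{OG}(l,2l)$ with $l\ge5$;*
- *the Cayley plane $E_6/P_1$ or the Freudenthal variety $E_7/P_7$.*

**Corollary.** *Let $X$ be in this list.*

1. *Every Poisson structure on $X$ has exactly one of three types: elliptic, trigonometric or rational. The elliptic type occurs exactly on the Grassmannians.*
2. *For fixed $n$, the schemes $\operatorname{Pois}(\mathrm{Gr}(k,n))$ with $3\le k\le n-3$ are equivariantly isomorphic.*
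3. *Every Poisson structure on $X$ is Poisson homogeneous for a topological Lie bialgebra structure on $\mathfrak g[[t]]$, acting through evaluation at $t=0$.*
4. *An elliptic structure on $\mathrm{Gr}(k,n)$ is not Poisson homogeneous for any Poisson–Lie structure on $SL_n$.*

Thus the homogeneity statement of [GSSV] extends to all Poisson structures once $\mathfrak{sl}_n$ is replaced by its current algebra, and it does not extend with $\mathfrak{sl}_n$ itself.

The second theorem locates the compatible brackets among all Poisson structures. It includes the case $k=2$.

**Theorem B.** *Let $X=\mathrm{Gr}(k,n)$ with $2\le k\le n-2$.*

1. *The set of $T$-invariant Poisson structures on $X$ is $\bigcup_{\sigma\in S_n}\sigma\mathcal L$. This is a union of $(n-1)!/2$ distinct linear spaces, indexed by the cyclic orders on $\{1,\dots,n\}$ up to reversal.*
2. *The closure of $SL_n\cdot\mathcal L$ is an irreducible component of $\operatorname{Pois}(X)$, of dimension $n(n-1)+\binom{n-1}{2}+1$. For general $\pi\in\mathcal L$, the scheme $\operatorname{Pois}(X)$ is smooth at $\pi$, and every Poisson structure sufficiently close to $\pi$ is conjugate to a compatible one.*

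For full flags no spectral parameter is needed. This follows quickly from a cohomology computation of Vilonen and Xue [VX].

**Theorem C.** *For $n\ge4$, every holomorphic Poisson structure on $SL_n/B$ is Poisson homogeneous for exactly one Poisson–Lie structure on $SL_n$.*

Theorem A reduces the rational case to the classification of rational r-matrices. That problem contains the classification of commuting matrices [BD1], so no explicit list should be expected there. We do not classify all Poisson structures on projective spaces, quadrics or $\mathrm{Gr}(2,n)$.

The proof of Theorem A shows that two problems are governed by the same quadratic equations. One is the Jacobi identity on $X$ (§2). The other is the existence of an r-matrix with a given constant term (§3).

**Conventions.** We identify $a_1\wedge\dots\wedge a_p$ with $\sum_\sigma\operatorname{sgn}(\sigma)\,a_{\sigma(1)}\otimes\dots\otimes a_{\sigma(p)}$. The Schouten bracket on the exterior algebra of a Lie algebra is
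$$[a_1\wedge\dots\wedge a_p,\ c_1\wedge\dots\wedge c_q]=\sum_{i,j}(-1)^{i+j}[a_i,c_j]\wedge a_1\cdots\widehat{a_i}\cdots a_p\wedge c_1\cdots\widehat{c_j}\cdots c_q .$$
For a bivector $s$ this gives $\operatorname{CYB}(s)=\frac12[s,s]$.

## 2. Polyvector fields on cominuscule varieties

For $a\in\mathfrak g$ put
$$da=[\Omega,a\otimes1]=\sum_i[b_i,a]\otimes b_i\in\wedge^2\mathfrak g .$$
The Killing form is invariant and its Casimir operator acts on $\mathfrak g$ as the identity. Hence
$$(da,u\otimes v)=(a,[u,v]),\qquad \mu(da)=-a. \tag{1}$$
In particular,
$$\wedge^2\mathfrak g=(\ker\mu\cap\wedge^2\mathfrak g)\oplus d\mathfrak g. \tag{2}$$

Let $J=\bigoplus J^p$ be the ideal of $\wedge\mathfrak g$ generated by $d\mathfrak g$. Since $d\mathfrak g$ is a $\mathfrak g$-submodule, the Leibniz rule gives $[J,\wedge\mathfrak g]\subset J$.

Fix a Borel subalgebra $\mathfrak b\subset\operatorname{Lie}P$ and a Cartan subalgebra $\mathfrak t\subset\mathfrak b$. Let $\theta$ be the highest root. An abelian ideal $\mathfrak a$ of $\mathfrak b$ is a sum of positive root spaces. If $\dim\mathfrak a=p$, then $\wedge^p\mathfrak a$ is the highest weight line of an irreducible submodule $V_{\mathfrak a}\subset\wedge^p\mathfrak g$. We use two theorems of Kostant.

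* **(K1)** [K2, K3] The modules $V_{\mathfrak a}$ are pairwise non-isomorphic, and $\wedge^p\mathfrak g=J^p\oplus\bigoplus_{\dim\mathfrak a=p}V_{\mathfrak a}$.
* **(K2)** [K1] If $\mathfrak u$ is abelian, then $\wedge^p\mathfrak u$ is the direct sum of the irreducible modules over the Levi factor of $P$ with highest weight lines $\wedge^p\mathfrak a$. Here $\mathfrak a$ runs over the $p$-dimensional ideals of $\mathfrak b$ contained in $\mathfrak u$.

**Lemma 1.** *Let $X=G/P$ be cominuscule. The map $\rho:\wedge^p\mathfrak g\to\mathfrak X^p$ is surjective and kills $J^p$. If every $p$-dimensional abelian ideal lies in $\mathfrak u$, its kernel equals $J^p$.*

*Suppose instead that an abelian ideal $\mathfrak a\not\subset\mathfrak u$ has roots $\beta_1,\dots,\beta_p$, and let $f_i$ span $\mathfrak g_{-\beta_i}$. Then $f_1\wedge\dots\wedge f_p$ lies in $\ker\rho$ but not in $J^p$.*

*Proof.* The cotangent space at $gP$ is $\operatorname{Ad}_g\mathfrak u$. Up to sign, the value of $\rho(v)$ there is the restriction of $(v,\cdot)$ to $\wedge^p\operatorname{Ad}_g\mathfrak u$. By (K2),
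$$\ker\rho=\Big(\bigoplus_{\mathfrak a\subset\mathfrak u,\ \dim\mathfrak a=p}V_{\mathfrak a}\Big)^{\perp}. \tag{3}$$
The unipotent radical of $P$ acts trivially on $\mathfrak u$. So (K2) and the Borel–Weil theorem give $\mathfrak X^p\cong\bigoplus V_{\mathfrak a}^*$, summed over the same ideals (compare [BS, Theorem B]). Comparing dimensions with (3) shows that $\rho$ is surjective.

By (1), $J^p$ is orthogonal to $\wedge^p\mathfrak c$ for every abelian subalgebra $\mathfrak c$. Taking $\mathfrak c=\operatorname{Ad}_g\mathfrak u$ gives $J^p\subset\ker\rho$. If all $p$-dimensional abelian ideals lie in $\mathfrak u$, the two spaces have the same dimension by (K1) and (3).

Finally, $f_1\wedge\dots\wedge f_p$ generates a copy of $V_{\mathfrak a}^*$. It is therefore orthogonal to $V_{\mathfrak a'}$ for all $\mathfrak a'\ne\mathfrak a$, and so lies in $\ker\rho$. It pairs nontrivially with $\wedge^p\mathfrak a$, so it is not in $J^p$. ∎

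**Lemma 2.** *If $X$ is in the list of Theorem A, then $\rho$ induces isomorphisms $\wedge^p\mathfrak g/J^p\cong\mathfrak X^p$ for $p\le3$.*

*Proof.* Every positive root can be raised to $\theta$ by adding simple roots one at a time. So an abelian ideal of dimension at most 3 involves only roots of height at least $\operatorname{ht}\theta-2$. The table lists these roots in Bourbaki's notation.

| Type | Roots of height $\ge\operatorname{ht}\theta-2$ | Roots of $\mathfrak u$ |
|---|---|---|
| $A_{n-1}$ | $\varepsilon_i-\varepsilon_j$ with $(i-1)+(n-j)\le2$ | $\varepsilon_i-\varepsilon_j$ with $i\le k<j$ |
| $C_l$, $l\ge3$ | $2\varepsilon_1,\ \varepsilon_1+\varepsilon_2,\ \varepsilon_1+\varepsilon_3,\ 2\varepsilon_2$ | $\varepsilon_i+\varepsilon_j$ with $i\le j$ |
| $D_l$, $l\ge5$ | $\varepsilon_1+\varepsilon_2,\ \varepsilon_1+\varepsilon_3,\ \varepsilon_1+\varepsilon_4,\ \varepsilon_2+\varepsilon_3$ | $\varepsilon_i+\varepsilon_j$ with $i<j$ |
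| $E_6$ | $\theta,\ \theta-\alpha_2,\ \theta-\alpha_2-\alpha_4$ | coefficient of $\alpha_1$ is 1 |
| $E_7$ | $\theta,\ \theta-\alpha_1,\ \theta-\alpha_1-\alpha_3$ | coefficient of $\alpha_7$ is 1 |

In each case they are roots of $\mathfrak u$. In type $A$ this uses $3\le k\le n-3$. Now apply Lemma 1. ∎

## 3. Reconstructing an r-matrix from its constant term

In this section $\mathfrak g$ is any simple Lie algebra of rank at least 3.

**Proposition 3.** *The constant term of every r-matrix satisfies $[r_0,r_0]\in J^3$. Conversely, let $v\in\wedge^2\mathfrak g$ satisfy $\mu(v)=0$ and $[v,v]\in J^3$. Then there is exactly one normalized r-matrix with $r_0=v$.*

We first solve the equation in formal series of two variables. We then show that the solution depends only on their difference and converges.

### 3.1. The Maurer–Cartan equation

Let $C^p=\wedge^p(\mathfrak g[t])$, viewed as the space of antisymmetric elements of $\mathfrak g^{\otimes p}[x_1,\dots,x_p]$. Let $C^p_m$ be its part of polynomial degree $m$. Put $Y=\Omega/(x-y)$ and define
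$$\delta f=[Y,\ f(x)\otimes1+1\otimes f(y)],\qquad f\in\mathfrak g[t].$$
Thus $\delta a=0$ for $a\in\mathfrak g$, and
$$\delta(at^{m+1})=da\sum_{i+j=m}x^iy^j. \tag{4}$$
Extend $\delta$ to an odd derivation of the wedge product. It maps $C^p_m$ to $C^{p+1}_{m-1}$, and
$$\delta(C^2_1)=d\mathfrak g\wedge\mathfrak g=J^3. \tag{5}$$

Pair $\mathfrak g[t]$ with the Lie algebra $\mathfrak n=\tau\mathfrak g[\tau]$ by letting $\langle at^i,u\tau^{j+1}\rangle$ be $(a,u)$ if $i=j$ and $0$ otherwise. By (1) and (4), $\delta$ is the transpose of the bracket of $\mathfrak n$. So, up to sign, $(C,\delta)$ is the graded dual of the Chevalley–Eilenberg chain complex of $\mathfrak n$. In particular $\delta^2=0$. The space $C^p_m$ is dual to the part of $\wedge^p\mathfrak n$ of $\tau$-degree $p+m$.

By its definition, $\delta$ is a 1-cocycle on $\mathfrak g[t]$. It is therefore also a graded derivation of the Schouten bracket. This is the usual differential graded Lie algebra of Yang's Lie bialgebra.

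For $s=\sum_{m\ge0}s_m$ with $s_m\in C^2_m$, we claim that
$$\operatorname{CYB}(Y+s)=\delta s+\tfrac12[s,s]. \tag{6}$$
Indeed, $\operatorname{CYB}(Y)=0$, and the term quadratic in $s$ is $\frac12[s,s]$. The linear term is the cyclic sum of $[Y^{12},s^{13}+s^{23}]$. For $s=f\wedge g$ this is the cyclic sum of $\delta f\otimes g-\delta g\otimes f$, which equals $\delta(f\wedge g)$.

Thus the Yang–Baxter equation for $Y+s$ is the system
$$\delta s_{m+1}=-\tfrac12\sum_{i+j=m}[s_i,s_j],\qquad m\ge0. \tag{7}$$

### 3.2. Vanishing of the higher obstructions

**Lemma 4.** *If $p\in\{2,3\}$ and $m>0$, every $\delta$-closed element of $C^p_m$ lies in $\delta(C^{p-1}_{m+1})$.*

*Proof.* Consider the untwisted affine root system $\widehat\Delta$ of $\mathfrak g$, with simple roots $\alpha_0,\dots,\alpha_l$ and simple reflections $\sigma_0,\dots,\sigma_l$. Call the coefficient of $\alpha_0$ in a root its *level*. For $w$ in the affine Weyl group put $\Phi_w=\widehat\Delta_+\cap w\widehat\Delta_-$.

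The Garland–Lepowsky theorem [GL] says that $H_p(\mathfrak n)$ is a direct sum of irreducible $\mathfrak g$-modules, indexed by the elements $w$ of length $p$ such that every root of $\Phi_w$ has positive level. The summand indexed by $w$ has $\tau$-degree equal to the sum of the levels of the roots in $\Phi_w$. It therefore suffices to show that all these levels equal 1 when $p\le3$.

A reduced word for such a $w$ is $\sigma_0\sigma_i$ or $\sigma_0\sigma_i\sigma_j$, with $i\ne0$ and $j\ne i$. The roots of $\Phi_w$ are $\alpha_0$, $\sigma_0\alpha_i$ and, in the second case, $\sigma_0\sigma_i\alpha_j$.

For a root $\beta$ of $\mathfrak g$, the level of $\sigma_0\beta$ is $\langle\beta,\theta^\vee\rangle$, which is at most 1 unless $\beta=\theta$. Since the rank is at least 3, $\theta$ involves at least three simple roots. So $\alpha_i\ne\theta$, and $\sigma_i\alpha_j\ne\theta$ when $j\ne0$.

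It remains to treat $j=0$. Then $\sigma_i\alpha_0=\alpha_0+c\alpha_i$ with $0\le c\le2$, since $\mathfrak g$ is not of type $G_2$. The level of $\sigma_0\sigma_i\alpha_0$ is $-1+c\langle\alpha_i,\theta^\vee\rangle\le1$. ∎

### 3.3. A differential equation

The next lemma follows the idea of Belavin and Drinfeld's reduction of two spectral parameters to one [BD2]. Define a commutative product on $\mathfrak g\otimes\mathfrak g$ by
$$(a\otimes b)*(a'\otimes b')=[a,a']\otimes[b,b'].$$

**Lemma 5.** *Let $R=Y+s$, where $s$ solves (7), and put $a(x)=\mu(s(x,x))$. Then*
$$\partial_xR=[a(x)\otimes1,R]+R*R,\qquad \partial_yR=[1\otimes a(y),R]-R*R. \tag{8}$$
*Consequently, if $r$ is an r-matrix and $a=\mu(r_0)$, then $\tilde r(z)=(e^{-z\operatorname{ad}a}\otimes1)\,r(z)$ is a normalized r-matrix. It has the same poles as $r$, and its constant term is $r_0+da$.*

*Proof.* Write the Yang–Baxter equation as $[R^{12},R^{13}+R^{23}]+[R^{13},R^{23}]=0$. By invariance, $\Omega^{12}$ commutes with $R^{13}(x_2,x_3)+R^{23}(x_2,x_3)$. So the contribution of $Y^{12}$ is
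$$\Big[\Omega^{12},\ \frac{R^{13}(x_1,x_3)-R^{13}(x_2,x_3)}{x_1-x_2}\Big].$$
We may now put $x_1=x_2=x$ and $x_3=y$. This gives
$$[\Omega^{12},\partial_xR^{13}]+[s^{12}(x,x),R^{13}+R^{23}]+[R^{13},R^{23}]=0.$$
Apply $\mu\otimes1$. By (1) and the Jacobi identity, the three terms become $-\partial_xR$, $[a(x)\otimes1,R]$ and $R*R$. This proves the first equation of (8). The second follows from $R(y,x)=-R^{21}(x,y)$.

If $R=r(x-y)$, then $a(x)=\mu(r_0)=a$ is constant. Adding the two equations gives $[a\otimes1+1\otimes a,r]=0$. Hence
$$\tilde r(x-y)=(e^{-x\operatorname{ad}a}\otimes e^{-y\operatorname{ad}a})\,r(x-y),$$
which is again a skew-symmetric solution, with the same poles. Its constant term is $r_0-[a\otimes1,\Omega]=r_0+da$, and $\mu$ kills this by (1). ∎

### 3.4. Proof of Proposition 3

The first assertion follows from (5) and the case $m=0$ of (7).

Now let $v$ be as in the statement. We claim that (7) has exactly one solution with
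$$s_0=v,\qquad \mu(s_m(x,x))=0\quad\text{for all }m. \tag{9}$$
By (1) and (4),
$$\mu\big(\delta(at^{m+1})(x,x)\big)=-(m+1)\,a\,x^m. \tag{10}$$

*Existence.* Suppose that $s_0,\dots,s_m$ satisfy (9) and the equations (7) of index less than $m$. We first solve the equation of index $m$. For $m=0$ this is possible by (5) and the hypothesis on $v$.

For $m>0$, put $S=s_0+\dots+s_m$ and $F=\delta S+\frac12[S,S]$. Then $F$ has no terms of degree less than $m$, and $F_m=\frac12\sum_{i+j=m}[s_i,s_j]$. The Jacobi identity $[[S,S],S]=0$ gives
$$\delta F=[\delta S,S]=[F,S].$$
In degree $m-1$ this reads $\delta F_m=0$. By Lemma 4 there is $s_{m+1}$ with $\delta s_{m+1}=-F_m$.

In both cases, (10) shows that adding a suitable $\delta(at^{m+2})$ to $s_{m+1}$ achieves (9). This completes the induction.

*Uniqueness.* Suppose two solutions satisfying (9) first differ in degree $m>0$. By (7), their difference in that degree is closed. By Lemma 4 it equals $\delta(at^{m+1})$ for some $a$. Then (9) and (10) force $a=0$, a contradiction. This proves the claim.

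Every normalized r-matrix with constant term $v$ gives a solution $s=r(x-y)-Y$ of (7) and (9). So there is at most one such r-matrix.

*Dependence on $x-y$.* Let $s$ be the solution just constructed and let $R=Y+s$. In (8) we have $a(x)=0$, so $(\partial_x+\partial_y)R=0$. Hence $R=r(x-y)$ for a formal series $r(z)=\Omega/z+\sum_{m\ge0}r_mz^m$ with $r_0=v$. Moreover $r'=r*r$.

*Convergence.* Comparing coefficients in $r'=r*r$ gives
$$m\,r_m=2\,\Omega*r_m+\sum_{i+j=m-1}r_i*r_j .$$
Choose a norm on $\mathfrak g\otimes\mathfrak g$ with $\|u*u'\|\le\|u\|\,\|u'\|$. For $m>4\|\Omega\|$ we obtain
$$\|r_m\|\le\frac2m\sum_{i+j=m-1}\|r_i\|\,\|r_j\|.$$
Choose $K$ such that $\|r_m\|\le\frac12K^{m+1}$ for the finitely many $m\le4\|\Omega\|$. By induction the same bound holds for all $m$. So $r$ converges in a punctured disc and is the required r-matrix. ∎

## 4. Proof of Theorem A and the Corollary

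**The map is well defined.** For any r-matrix, Proposition 3 and Lemma 1 give $[\rho(r_0),\rho(r_0)]\in\rho(J^3)=0$.

**Bijectivity for $X$ in the list.** By Lemma 2 and (2), each $\pi\in\mathfrak X^2$ equals $\rho(v)$ for a unique $v\in\wedge^2\mathfrak g$ with $\mu(v)=0$. By Lemma 2 for $p=3$, the bivector $\pi$ is Poisson if and only if $[v,v]\in J^3$. By Proposition 3, this holds if and only if $v$ is the constant term of a normalized r-matrix, and that r-matrix is then unique.

**Failure in the other cases.** Up to diagram automorphisms, the remaining cominuscule varieties of rank at least 3 are $\mathbb P^{n-1}$ and $\mathrm{Gr}(2,n)$ with $n\ge4$, and the quadrics of types $B_l$ ($l\ge3$) and $D_l$ ($l\ge4$). We use the vectors $f_i$ of Lemma 1, which commute with each other.

For $\mathbb P^{n-1}$, the abelian ideal with roots $\varepsilon_1-\varepsilon_n$ and $\varepsilon_2-\varepsilon_n$ is not contained in $\mathfrak u$. The element $v=f_1\wedge f_2$ satisfies $\mu(v)=0$, $[v,v]=0$ and $\rho(v)=0$. The normalized r-matrices with constant terms $v$ and $0$ thus have the same image, and the map is not injective.

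For $\mathrm{Gr}(2,n)$ and the quadrics, all roots of height at least $\operatorname{ht}\theta-1$ are roots of $\mathfrak u$. So the kernel of $\rho$ on $\wedge^2\mathfrak g$ is $J^2$. However, $\mathfrak u$ does not contain the abelian ideal whose roots $\beta_1,\beta_2,\beta_3$ are, respectively,
$$\varepsilon_1-\varepsilon_n,\ \varepsilon_2-\varepsilon_n,\ \varepsilon_3-\varepsilon_n\qquad\text{or}\qquad \varepsilon_1+\varepsilon_2,\ \varepsilon_1+\varepsilon_3,\ \varepsilon_2+\varepsilon_3 .$$
Choose $h\in\mathfrak t$ with $(\beta_1+\beta_2)(h)\ne0$, and put $v=f_1\wedge f_2+h\wedge f_3$. Then
$$[v,v]=\pm2(\beta_1+\beta_2)(h)\,f_1\wedge f_2\wedge f_3 .$$
By Lemma 1, $\rho(v)$ is Poisson and $[v,v]\notin J^3$. If $\rho(v)=\rho(r_0)$ for an r-matrix $r$, then $v-r_0\in J^2$. This gives $[v,v]\equiv[r_0,r_0]\equiv0$ modulo $J^3$, a contradiction. So the map is not surjective. ∎

**Proof of the Corollary.** Part 1 follows from Theorem A and [BD1]. By Lemma 5, all r-matrices that produce a given $\pi$, normalized or not, have the same poles and hence the same type.

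For part 2, Lemma 2 identifies each of these schemes with
$$\{v\in\wedge^2\mathfrak g/J^2:\ [v,v]=0\text{ in }\wedge^3\mathfrak g/J^3\},$$
which does not involve $k$.

For part 3, write $\pi=\rho(r_0)$. The r-matrix defines the usual Lie cobracket $\delta_rf=[r(x-y),f(x)\otimes1+1\otimes f(y)]$ on $\mathfrak g[[t]]$. By (4),
$$(\delta_rf)(0,0)=d(f'(0))+[r_0,f(0)].$$
Since $\rho$ kills $d\mathfrak g$, we get $[\pi,\rho(f(0))]=\rho\big((\delta_rf)(0,0)\big)$. This identity says that the transitive action $f\mapsto\rho(f(0))$ is a Poisson action of the Lie bialgebra.

For part 4, recall that the Poisson–Lie structures on a simple group $G$ correspond bijectively to the elements $s\in\wedge^2\mathfrak g$ with $[s,s]$ invariant. With the appropriate choice of sign for $s$, a Poisson structure $\pi$ on a flag variety $G/P$ is Poisson homogeneous exactly when $\pi-\rho(s)$ is $G$-invariant. There is no nonzero invariant bivector field, because $0$ is not a weight of $\wedge^2(\mathfrak g/\operatorname{Lie}P)$. Hence
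$$\pi\text{ is Poisson homogeneous for }s\iff\pi=\rho(s). \tag{11}$$

The space $(\wedge^3\mathfrak g)^G$ is spanned by
$$\varphi=[\Omega^{12},\Omega^{13}]=-[\Omega^{12},\Omega^{23}]=[\Omega^{13},\Omega^{23}].$$
Write $\operatorname{CYB}(s)=-\kappa^2\varphi$. Put $\psi(z)=\kappa\coth\kappa z$, or $\psi(z)=1/z$ if $\kappa=0$, and write $\psi_{ij}=\psi(x_i-x_j)$. In $\operatorname{CYB}(\psi\Omega+s)$ the mixed terms vanish by invariance of $\Omega$. The addition formula for $\coth$ then gives
$$\operatorname{CYB}(\psi\Omega+s)=(\psi_{12}\psi_{13}-\psi_{12}\psi_{23}+\psi_{13}\psi_{23}-\kappa^2)\,\varphi=0 .$$
So $\psi\Omega+s$ is an r-matrix with constant term $s$, and its group of poles has rank at most 1. Therefore $\rho(s)$ is not elliptic. ∎

## 5. Proof of Theorem B

As in [GSSV], points of $X=\mathrm{Gr}(k,n)$ are row spaces of $k\times n$ matrices, and $SL_n$ acts on the right. Since $2\le k\le n-2$, all abelian ideals of dimension at most 2 lie in $\mathfrak u$. Lemma 1 gives $\mathfrak X^1=\mathfrak g$ and $\mathfrak X^2=\wedge^2\mathfrak g/d\mathfrak g$.

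### 5.1. Invariant Poisson structures

For a skew-symmetric $n\times n$ matrix $a$, put
$$\pi_a=\rho\Big(\sum_{i<j}a_{ij}\,E_{ij}\wedge E_{ji}\Big),\qquad c_{ijl}=a_{ij}+a_{jl}+a_{li}.$$
Every $T$-invariant bivector field has the form $\pi_a+\rho(s)$ with $s\in\wedge^2\mathfrak t$.

The zero weight space of $d\mathfrak g$ is $d\mathfrak t$. It corresponds to $s=0$ and $a_{ij}=h_i-h_j$, and these are exactly the matrices $a$ with $c=0$. So an invariant bivector field determines, and is determined by, the pair $(c,s)$.

The element $s$ has zero Schouten bracket with everything of weight zero. Hence $\pi_a+\rho(s)$ is Poisson if and only if $\pi_a$ is.

Fix a $k$-subset $I\subset\{1,\dots,n\}$. Consider the chart of matrices with rows labelled by $I$ whose columns in $I$ form the identity matrix. Its coordinates are the remaining entries $y_{ij}$, with $i\in I$ and $j\notin I$. For $u\ne v$, the vector field $\xi_{uv}=\rho(E_{uv})$ acts by
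$$\xi_{uv}(y_{ij})=\begin{cases}\delta_{vj}\,y_{iu}&u,v\notin I,\\ \delta_{ui}\,\delta_{vj}&u\in I,\ v\notin I,\\ -\delta_{ui}\,y_{vj}&u,v\in I,\\ -y_{iu}\,y_{vj}&u\notin I,\ v\in I.\end{cases}$$
Since $\pi_a=\sum_{u\ne v}a_{uv}\,\xi_{uv}\otimes\xi_{vu}$, its bracket is
$$\{y_{ij},y_{pq}\}=(a_{ip}+a_{pq}+a_{qj}+a_{ji})\,y_{iq}\,y_{pj}. \tag{12}$$
For $a_{ij}=\frac12\operatorname{sign}(j-i)$ this is the formula for $\pi_{\rm st}$ in [GSSV, §4]. In that case $c_{ijl}=\frac12$ for $i<j<l$. In particular $\dim\mathcal L=\binom{n-1}2+1$.

Take any four distinct indices and call them $1,2,3,4$. Since $2\le k\le n-2$, we can choose $I$ containing $1,2$ and not containing $3,4$. Then (12) gives
$$\begin{aligned}
\{y_{13},y_{14}\}&=-c_{134}\,y_{13}y_{14}, &\{y_{14},y_{23}\}&=(c_{123}+c_{134})\,y_{13}y_{24},\\
\{y_{13},y_{23}\}&=c_{123}\,y_{13}y_{23}, &\{y_{13},y_{24}\}&=(c_{124}-c_{134})\,y_{14}y_{23}.
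\end{aligned}$$
The cyclic sum of $\{y_{13},\{y_{14},y_{23}\}\}$ is therefore
$$(c_{123}+c_{134})(c_{124}-c_{134})\,y_{13}y_{14}y_{23}+(c_{134}^2-c_{123}^2)\,y_{13}^2y_{24}. \tag{13}$$

Suppose that $\pi_a$ is Poisson. By (13), $c^2$ takes the same value on any two triples that share two indices. Any two triples are joined by a chain of such steps. So there is a number $\kappa$ with $c_{ijl}=\pm\kappa$ for all distinct $i,j,l$. If $\kappa=0$, then $\pi_a=0$.

Let $\kappa\ne0$. Replacing $a_{ij}$ by $a_{ij}+a_{jn}-a_{in}$ does not change $c$. We may thus assume that $a_{in}=0$, and then $a_{ij}=c_{ijn}=\pm\kappa$ for distinct $i,j<n$. Write $i\prec j$ if $a_{ij}=\kappa$. A cycle $i\prec j\prec l\prec i$ would give $c_{ijl}=3\kappa$, which is impossible. Hence $\prec$ is a total order on $\{1,\dots,n-1\}$.

Declare $n$ to be the largest element. Then $c_{ijl}=\kappa$ whenever $i\prec j\prec l$. Therefore $\pi_a=2\kappa\,\sigma\pi_{\rm st}$ for a permutation $\sigma$.

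Conversely, every element of $\sigma\mathcal L$ is invariant and Poisson. Two of the spaces $\sigma\mathcal L$ coincide exactly when their functions $c$ agree up to sign, that is, when the corresponding cyclic orders are equal or opposite. This proves part 1. (The cyclic invariance of $\pi_{\rm st}$, which is visible here, is due to Yakimov [Ya].)

### 5.2. The irreducible component

The Zariski tangent space to $\operatorname{Pois}(X)$ at $\pi\in\mathcal L$ is
$$Z_\pi=\{v\in\mathfrak X^2:[\pi,v]=0\}.$$
It is a sum of $T$-weight spaces. We show that for general $\pi\in\mathcal L$,
$$Z_\pi=\mathcal L\oplus\bigoplus_{\alpha}[\pi,\rho(\mathfrak g_\alpha)], \tag{14}$$
where $\alpha$ runs over the roots and each summand $[\pi,\rho(\mathfrak g_\alpha)]$ is a line.

*Weight zero.* Suppose that the coefficient of $\pi_{\rm st}$ in $\pi$ is nonzero. Let $c$ be the function attached to $\pi$, and let $\dot c$ be the function attached to an invariant $v\in Z_\pi$. Polarizing the last coefficient of (13) shows that $c_{ijl}\dot c_{ijl}$ does not depend on the triple. Since $c_{ijl}^2$ is a nonzero constant, $\dot c$ is proportional to $c$. So $v\in\mathcal L$.

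*Weight $\lambda\ne0$.* We must show that the complex
$$0\to\mathfrak X^1_\lambda\xrightarrow{[\pi,\cdot]}\mathfrak X^2_\lambda\xrightarrow{[\pi,\cdot]}\mathfrak X^3_\lambda \tag{15}$$
is exact for general $\pi$. Exactness is a Zariski open condition on $\pi\in\mathcal L$, and only finitely many weights occur. So it suffices to find one suitable $\pi$ for each $\lambda$.

Choose a general $h\in\ker\lambda\subset\mathfrak t$, and choose $h'\in\mathfrak t$ with $\lambda(h')=1$. For $\pi=\rho(h'\wedge h)$, the maps in (15) are, up to sign, wedge multiplication by $\xi=\rho(h)$.

The element $h$ lies on at most one root hyperplane, so at most one pair of its diagonal entries coincide. The zeros of $\xi$ are the $h$-invariant subspaces, and these form a finite union of points and lines. Since $\dim X\ge4$, this locus has codimension at least 3. The Koszul complex
$$0\to\mathcal O_X\xrightarrow{\ \xi\ }T_X\xrightarrow{\xi\wedge}\wedge^2T_X\xrightarrow{\xi\wedge}\wedge^3T_X$$
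is therefore exact [Ei, Theorem 17.4]. As $H^1(X,\mathcal O_X)=0$, the sequence $0\to\mathbb C\to\mathfrak X^1\to\mathfrak X^2\to\mathfrak X^3$ of global sections is exact too. Its part of weight $\lambda$ is (15). This proves (14).

Now fix a general $\pi\in\mathcal L$. Near $\pi$, the scheme $\operatorname{Pois}(X)$ lies in a complex submanifold $M\subset\mathfrak X^2$ with tangent space $Z_\pi$. By (14), the action map $SL_n\times\mathcal L\to\operatorname{Pois}(X)$ is a submersion to $M$ at $(1,\pi)$. So $SL_n\cdot\mathcal L$, $\operatorname{Pois}(X)$ and $M$ coincide near $\pi$.

Since $SL_n\cdot\mathcal L$ is irreducible, its closure is an irreducible component. By (14) its dimension is $\dim\mathcal L+n(n-1)$. This proves part 2. ∎

## 6. Proof of Theorem C

Let $G=SL_n$ and $X=G/B$, with $n\ge4$. Write $\mathfrak b$ also for the homogeneous vector bundle with fibre $\mathfrak b$. Vilonen and Xue [VX, §§5.1–5.3] prove the following.

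- The bundle $\mathfrak b$ has no cohomology.
- The only cohomology of $\mathfrak b^{\otimes2}$ is the trivial module $\mathbb C$ in degree 1.
- $H^2(X,\mathfrak b^{\otimes3})$ is a trivial $G$-module.

The sequence $0\to\mathfrak b\to\mathfrak g\otimes\mathcal O_X\to T_X\to0$ gives the resolution
$$0\to S^p\mathfrak b\to S^{p-1}\mathfrak b\otimes\mathfrak g\to\dots\to\mathcal O_X\otimes\wedge^p\mathfrak g\to\wedge^pT_X\to0 .$$
For $p=2$ it yields an exact sequence
$$0\to H^1(S^2\mathfrak b)\to\wedge^2\mathfrak g\xrightarrow{\ \rho\ }\mathfrak X^2\to H^2(S^2\mathfrak b).$$
The bundle $S^2\mathfrak b$ is a direct summand of $\mathfrak b^{\otimes2}$, and $(\wedge^2\mathfrak g)^G=0$. Hence $S^2\mathfrak b$ has no cohomology, and $\rho:\wedge^2\mathfrak g\to\mathfrak X^2$ is an isomorphism.

For $p=3$, the resolution now identifies the kernel of $\rho:\wedge^3\mathfrak g\to\mathfrak X^3$ with $H^2(S^3\mathfrak b)$, which is a trivial $G$-module. Conversely, $\rho$ kills $(\wedge^3\mathfrak g)^G$, because $0$ is not a weight of $\wedge^3(\mathfrak g/\mathfrak b)$. So the kernel is exactly $(\wedge^3\mathfrak g)^G$.

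Thus every bivector field on $X$ equals $\rho(s)$ for a unique $s\in\wedge^2\mathfrak g$, and it is Poisson exactly when $[s,s]$ is invariant. Theorem C now follows from (11). ∎

## References

[BD1] A. Belavin, V. Drinfeld, *Solutions of the classical Yang–Baxter equation for simple Lie algebras*, Funct. Anal. Appl. 16 (1982), 159–180.

[BD2] A. Belavin, V. Drinfeld, *The classical Yang–Baxter equation for simple Lie algebras*, Funct. Anal. Appl. 17 (1983), 220–221.

[BS] P. Belmans, M. Smirnov, *Hochschild cohomology of generalised Grassmannians*, arXiv:1911.09414.

[DS] J. Donin, S. Shnider, *Quantum symmetric spaces*, arXiv:hep-th/9412031.

[Ei] D. Eisenbud, *Commutative Algebra with a View Toward Algebraic Geometry*, Springer, 1995.

[ES] I. Eisner, S. Stella, *Exotic cluster structures on $Sp_{2n}$*, arXiv:2611.22053.

[GL] H. Garland, J. Lepowsky, *Lie algebra homology and the Macdonald–Kac formulas*, Invent. Math. 34 (1976), 37–76.

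[GSSV] M. Gekhtman, M. Shapiro, A. Stolin, A. Vainshtein, *Poisson structures compatible with the cluster algebra structure in Grassmannians*, arXiv:0909.0361.

[HP] Z. Hua, A. Polishchuk, *Feigin–Odesskii brackets associated with Kodaira cycles and positroid varieties*, arXiv:2404.03935.

[K1] B. Kostant, *Lie algebra cohomology and the generalized Borel–Weil theorem*, Ann. of Math. 74 (1961), 329–387.

[K2] B. Kostant, *Eigenvalues of a Laplacian and commutative Lie subalgebras*, Topology 3, suppl. 2 (1965), 147–159.

[K3] B. Kostant, *On $\wedge\mathfrak g$ for a semisimple Lie algebra $\mathfrak g$, as an equivariant module over the symmetric algebra $S(\mathfrak g)$*, Adv. Stud. Pure Math. 26 (2000), 129–144.

[LM] J.-H. Lu, M. Matviichuk, *Deformations of T-log-symplectic log-canonical Poisson structures and symmetric Poisson CGL extensions*, preprint.

[LPT] F. Loray, J. V. Pereira, F. Touzet, *Foliations with trivial canonical bundle on Fano 3-folds*, Math. Nachr. 286 (2013), 921–940.

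[LV] Z. Liu, D. Voloshyn, *Belavin–Drinfeld bivectors and Poisson deformations*, arXiv:2611.21263.

[Po] A. Polishchuk, *Poisson structures and birational morphisms associated with bundles on elliptic curves*, arXiv:alg-geom/9712022.

[St] A. Stolin, *On rational solutions of Yang–Baxter equation for $\mathfrak{sl}(n)$*, Math. Scand. 69 (1991), 57–80.

[VX] K. Vilonen, T. Xue, *The null-cone and cohomology of vector bundles on flag varieties*, arXiv:1505.07619.

[Ya] M. Yakimov, *Cyclicity of Lusztig's stratification of Grassmannians and Poisson geometry*, arXiv:0902.2181.
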